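\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\lb}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\vb}{\boldsymbol{\beta}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}

\title{Zero dispersion limit of the Camassa--Holm equation and Whitham equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Cauchy problem for the Camassa--Holm (CH) equation with slowly varying initial data is described, for all times, by the Whitham equations. The zero dispersion limit of the conservative solutions exists for every bounded profile, with no assumption on its sign, decay or number of humps. If the profile is continuous almost everywhere, the limit is given by the unique weak solution of the multi-phase Whitham equations. Where the number of phases is finite, the oscillations converge in measure to the corresponding finite-gap waves. For real analytic non-breaking profiles the number of phases is finite, and the Whitham solution is classical, on an open set of full measure.
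\end{abstract}

\section{Introduction}

In slow variables, the integrable shallow water equation of Camassa and Holm \cite{CH} reads
\begin{equation}\label{ch}
u_t+(3u+2\nu)u_x=\ep^2(u_{xxt}+2u_xu_{xx}+uu_{xxx}),
\end{equation}
where $\nu$ is a constant and $\ep>0$ is small. We denote the momentum by $m=u-\ep^2u_{xx}$. When $m+\nu$ changes sign a smooth solution may break, but it can be continued as a conservative weak solution \cite{BC,GHR}. For $\ep=0$ one obtains the Hopf equation, whose solutions in general develop shocks. For small $\ep$ one observes rapid modulated oscillations in place of the shocks.

Abenda and Grava \cite{AG} averaged the Lagrangian of (\ref{ch}) over the periodic travelling waves. They found that the one-phase Whitham equations have Riemann invariants $-\nu<\beta_1<\beta_2<\beta_3$ and take the form
\begin{equation}\label{ag}
\partial_t\beta_i+C_i(\vb)\,\partial_x\beta_i=0,\qquad
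C_i=\frac{\partial_{\beta_i}\omega}{\partial_{\beta_i}k},
\end{equation}
with wave number and frequency given by
\[
\frac{\pi}{k}=\int_{\beta_1}^{\beta_2}
\sqrt{\frac{\mu+\nu}{(\mu-\beta_1)(\mu-\beta_2)(\mu-\beta_3)}}\,d\mu,
\qquad \omega=(\beta_1+\beta_2+\beta_3+2\nu)k.
\]
They proved that (\ref{ag}) is hyperbolic and bi-Hamiltonian, and they left open whether it describes the Cauchy problem for (\ref{ch}).

The modulation equations have since been studied in their own right. The multi-phase system appears in \cite{AG2}. Grava, Pierce and Tian \cite{GPT} solved (\ref{ag}) for step data and for a class of monotone data, and Johnson and Oregero \cite{JO} related its strict hyperbolicity to spectral modulational stability. Less is known about the limit $\ep\to0$ itself. Abenda, Grava and Klein \cite{AGK} gave numerical evidence for the Whitham description. Li, Yu and Zhu \cite{LYZ} proved convergence to the Hopf solution for a short time, and Guelmame \cite{Gu} showed that strong convergence to the entropy solution can fail after the shock. To our knowledge, even the existence of the limit after the shock has not been proved.

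For the Korteweg--de Vries (KdV) equation the limit was found by Lax and Levermore \cite{LL}, and the oscillations were described by Venakides \cite{V} and by Deift, Venakides and Zhou \cite{DVZ}, starting from approximate scattering data. Claeys and Grava \cite{CG} obtained edge asymptotics for exact analytic data with one hump. Recently Quastel and Rodriguez \cite{QR} proved the existence of the weak KdV limit for all $L^2$ data by large deviation methods. The reciprocal transformation of \cite{AG} does not carry these results over to CH, because it leads to a negative flow of the KdV hierarchy.

In this work we solve the problem left open in \cite{AG}. We assume only that the initial momenta are uniformly bounded and converge locally in $L^1$ to a profile $u_0$. This covers every fixed datum with two bounded derivatives. We prove that the solutions converge weakly at every time. Following Flaschka, Forest and McLaughlin \cite{FFM}, we write the Whitham equations of all genera as a single conservation law
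\begin{equation}\label{ffm}
\partial_tp(\lb)+\partial_xq(\lb)=0
\end{equation}
for the quasi-momentum and the quasi-energy. If $u_0$ is continuous almost everywhere, then (\ref{ffm}) has exactly one weak solution, and no entropy condition is needed to select it. This solution gives both the weak limit and, where its genus is finite, the shape of the oscillations (Theorem~\ref{main}). The continuity assumption cannot be dropped (Remark~\ref{sharp}). If $u_0+\nu$ is positive and real analytic, the genus is finite and the equations hold in Riemann invariant form on an open set of full measure (Theorem~\ref{analytic}).

The proof does not use scattering data. Let $L_A(\lb)$ be the limiting exponential growth rate of the Weyl solution at the point $A=(x,t)$. Then $|L_A-L_B|$ is the growth rate of the transfer matrix from $B$ to $A$, and so it is subharmonic in $\lb$. Our main observation is that this property determines the limit and implies the modulation equations.

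Several of our tools are borrowed. The quasi-momentum as a mean of Weyl functions, the subharmonicity of growth rates and the argument for reflectionlessness come from the theory of ergodic Schr\"odinger operators \cite{JM,CS,Ko,Cr}. Weyl functions for the conservative CH flow were developed by Eckhardt and Kostenko, see \cite{EK}. From free boundary problems we take the monotonicity inequality of \cite{ACF} and the barrier of \cite{ACS}; a related separation of phases is proved in \cite{ALP}. The uniqueness proof uses renormalization in the spirit of \cite{DL}. For analytic data we use the squaring device of \cite{Le,DKM} and a genericity argument like those of \cite{KM,FR}.

We do not determine the phase shift of the oscillations or a rate of convergence. Our assumptions allow translations of the data by $O(\ep)$, so they do not fix the phase. The phase formula conjectured in \cite{AGK} for a fixed datum remains open.

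\section{Whitham equations with any number of phases}

In this section we define weak solutions of the Whitham equations and state the main theorems. The substitution $u(x,t)\mapsto u(x-\nu t,t)+\nu$ reduces (\ref{ch}) to the case $\nu=0$ and adds $\nu$ to the $\beta_i$ and to the speeds. From now on $\nu=0$. We fix $K>0$, $V\ge20K$ and $0<t_*\le\infty$, write $\lb=s+i\eta$ and $\C^*=\C\setminus\{0\}$, and put
\[
\Pi=\R\times[0,t_*),\quad \Omega=\C\setminus[-K,K],\quad
D=\{0<|\lb|<2K\},\quad I=D\cap\R.
\]
A function given on $\Omega$ is called subharmonic in $D$ if it has a subharmonic extension from $D\cap\Omega$ to $D$. The extension is unique, and we denote it by the same letter.

\subsection{Modulation equations in Riemann invariant form}

A \emph{state} is a pair $(p,q)$ of functions holomorphic in $\Omega$ and real on $\Omega\cap\R$ such that, with $\gamma=\re p$ and $\delta=\re q$,
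\begin{itemize}
\item[(S1)] $p=1+O(1/\lb)$ and $q=2\lb+O(1/\lb)$ at infinity;
\item[(S2)] $V\gamma+\delta$ and $V\gamma-\delta$ are nonnegative and subharmonic in $D$;
\item[(S3)] the measure $\Delta\gamma$ in $D$ is carried by an open subset $\mathcal B$ of $I$ on which $\gamma=0$.
\end{itemize}
The components of $\mathcal B$ are the bands. The \emph{mean value} $\bar u$ of the state is defined by $p=1-\bar u/(2\lb)+O(\lb^{-2})$. The state has \emph{genus} $g$ if one can take
\[
\mathcal B=(0,\beta_1)\cup(\beta_2,\beta_3)\cup\dots\cup(\beta_{2g},\beta_{2g+1}),
\quad 0<\beta_1<\dots<\beta_{2g+1}\le K.
\]
In that case we put $E=\overline{\mathcal B}\cup\{0\}$ and $R(\lb)=\lb\prod_i(\lb-\beta_i)$, with $\sqrt R\sim\lb^{g+1}$ at infinity.

\begin{proposition}\label{states}
Each such vector $\vb$ corresponds to exactly one state. If $\vb(x,t)$ is of class $C^1$, equation (\ref{ffm}) is equivalent to
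\begin{equation}\label{diag}
\partial_t\beta_i+C_i(\vb)\,\partial_x\beta_i=0,\qquad
C_i=\frac{dq}{dp}\Big|_{\lb=\beta_i},\quad i=1,\dots,2g+1.
\end{equation}
For $g=0$ this is the Hopf equation, and for $g=1$ it is (\ref{ag}).
\end{proposition}

To prove the proposition, note that (S2) gives $|\delta|\le V\gamma$ and $|\Delta\delta|\le V\Delta\gamma$ in $D$. Hence $\gamma$ and $\delta$ are harmonic off $E$, vanish continuously on the bands and are bounded near the $\beta_i$. At the origin, positivity allows at most a simple pole in the coordinate $\sqrt{-\lb}$. By the maximum principle $\gamma$ is the Martin function of $(\C\cup\{\infty\})\setminus E$ with pole at $0$ and $\gamma(\infty)=1$, and
\[
\delta=2s-H+H(\infty)\gamma,
\]
where $H$ is the bounded harmonic function in this domain equal to $2s$ on $E$.

Conversely, these two functions define a state. Indeed $|H|\le2K$, and Harnack's inequality gives $\gamma\ge1/3$ on $|\lb|=2K$. Thus $|2s-H|\le18K\gamma$ on this circle and, by the maximum principle, in $D$. So $V\gamma\pm\delta$ are nonnegative, vanish on $E\setminus\{0\}$ and are harmonic elsewhere in $D$, which gives (S2).

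By reflection, $dp$ and $dq$ are Abelian differentials on the curve $w^2=R(\lb)$, and they depend smoothly on $\vb$. By Hopf's lemma $\gamma$ vanishes at $\beta_i$ exactly like a square root, so $\partial_{\beta_i}\gamma$ has a pole at $\beta_i$ and at no other $\beta_j$. In $\partial_{\beta_i}\delta-C_i\partial_{\beta_i}\gamma$ this pole cancels. The difference is therefore a multiple of $\gamma$, and it vanishes at infinity. We obtain
\begin{equation}\label{var}
\partial_{\beta_i}q=C_i\,\partial_{\beta_i}p .
\end{equation}
Since the $\partial_{\beta_i}p$ are linearly independent, (\ref{ffm}) is equivalent to (\ref{diag}).

For $g=0$ the state is
\begin{equation}\label{g0}
p=\sqrt{1-\beta_1/\lb},\qquad q=(\beta_1+2\lb)p,
\end{equation}
so $\bar u=\beta_1$ and $C_1=3\beta_1$. For $g=1$ and $c=\beta_1+\beta_2+\beta_3$ it is
\begin{equation}\label{g1}
p=\frac{k\sqrt{R(\lb)}}{\pi\lb}\int_{\beta_1}^{\beta_2}
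\frac{\mu\,d\mu}{(\lb-\mu)|R(\mu)|^{1/2}},\qquad
q=cp+\frac{2\sqrt{R(\lb)}}{\lb}.
\end{equation}
Indeed these functions satisfy (S1), have the permitted singularities and are imaginary on the bands. On the upper side of $(\beta_1,\beta_2)$ they have the constant imaginary parts $k$ and $\omega=ck$. Then (\ref{var}) gives $\partial_{\beta_i}\omega=C_i\partial_{\beta_i}k$, that is $(C_i-c)\partial_{\beta_i}k=k\ne0$, and (\ref{ag}) follows.\done

By the symmetry $\lb\mapsto-\lb$, formula (\ref{g0}) defines a state for $-K\le\beta_1<0$ too, and trivially for $\beta_1=0$. We count these states as having genus zero.

A \emph{$g$-phase wave} with parameters $\vb$ is a function
$U(X,T)=\sum_i\beta_i-2\sum_{j=1}^g\mu_j$, where the $\mu_j(X,T)\in[\beta_{2j-1},\beta_{2j}]$ are smooth and $F=\prod_j(\lb-\mu_j)$ satisfies
\begin{equation}\label{wave}
\begin{split}
&\lb^2(F_X^2-2FF_{XX}+F^2)-\lb(U-U_{XX})F^2=R(\lb),\\
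&F_T+(U+2\lb)F_X=U_XF.
\end{split}
\end{equation}
These are the usual relations for the finite-gap solutions of CH with $\ep=1$, see \cite{GH}. For $g=0$ the wave is the constant $\beta_1$. For $g=1$ the relations give $\mu_T+c\mu_X=0$ and $\mu\mu_X^2=\prod_i(\mu-\beta_i)$, and $\mu$ is not constant on any interval because the zeros of $R$ are simple. So $U$ is a translate of the periodic travelling wave averaged in \cite{AG}.

\subsection{The Cauchy problem}

Let $u_0$ be measurable with $|u_0|\le K$. A \emph{potential} with datum $u_0$ is a function $\Theta(x,t,\lb)$ on $\Pi\times\Omega$ which is holomorphic in $\lb$, real for real $\lb$, Lipschitz in $(x,t)$ locally uniformly in $\lb$, and satisfies
\begin{equation}\label{pot}
\Theta=x-2\lb t+O(1/\lb)\quad(\lb\to\infty),\qquad
\Theta(x,0,\lb)=\int_0^x\sqrt{1-u_0(y)/\lb}\;dy .
\end{equation}
By the theorems of Rademacher and Vitali, at almost every $(x,t)$ it is differentiable for all $\lb$. We call $\Theta$ a \emph{weak solution} of the Whitham equations if $(p,q)=(\Theta_x,-\Theta_t)$ is a state almost everywhere. This is the integrated form of (\ref{ffm}) with initial states of genus zero.

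The definition of conservative solutions is recalled in Section~\ref{weyl}. It includes the classical solutions with bounded derivatives.

\begin{theorem}\label{main}
Let $u^\ep$ be conservative solutions of (\ref{ch}) in $\Pi$ whose initial momenta satisfy
\begin{equation}\label{data}
|m^\ep(\cdot,0)|\le K,\qquad m^\ep(\cdot,0)\to u_0\ \text{ in }L^1_{\rm loc}(\R)\ \text{ as }\ep\to0 .
\end{equation}
\begin{itemize}
\item[(a)] We have $|u^\ep|\le2K$. For every $t$, the functions $u^\ep(\cdot,t)$ converge weakly-$*$ in $L^\infty(\R)$ to a limit which depends only on $u_0$.
\end{itemize}
Assume in addition that $u_0$ is continuous almost everywhere.
\begin{itemize}
\item[(b)] The Whitham equations have exactly one weak solution with datum $u_0$. The limit in (a) equals its mean value $\bar u(x,t)$ almost everywhere.
\item[(c)] Let $\Pi_g$ be the set where this solution has genus $g$. The distance in $C_{\rm loc}(\R^2)$ from the function
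\[
(X,T)\mapsto u^\ep(x+\ep X,t+\ep T)
\]
to the set of $g$-phase waves with parameters $\vb(x,t)$ tends to zero in measure on bounded subsets of $\Pi_g$. In particular $u^\ep\to\bar u$ in $L^1$ on bounded subsets of $\Pi_0$.
\end{itemize}
\end{theorem}

Every $u_0$ with $|u_0|\le K$ occurs in (\ref{data}) with $t_*=\infty$. It suffices to take for $m^\ep(\cdot,0)$ the restriction of $u_0$ to $|x|<1/\ep$, which gives a datum in $H^1(\R)$.

\begin{theorem}\label{analytic}
Let $u_0$ be real analytic with $0<u_0\le K$. There is a relatively open set $\mathcal O\subset\Pi$, whose complement meets every line $t={\rm const}$ in a null set, such that on each component of $\mathcal O$ the weak solution has constant finite genus and the $\beta_i$ are $C^1$ solutions of (\ref{diag}).
\end{theorem}

\begin{remark}\rm
A continuous family of states which solves (\ref{diag}) away from finitely many $C^1$ curves satisfies (\ref{ffm}) in distributions. If it attains the initial states, it is therefore the zero dispersion limit. The state (\ref{g1}) tends to the genus zero state of the remaining invariant when two adjacent $\beta_i$ merge, so the usual matching conditions give continuity. Theorem~\ref{main} thus justifies the Hopf solution up to its breaking time, and the self-similar dispersive shocks of \cite[Section 4]{GPT} for all times.
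\end{remark}

\section{Weyl functions and uniform estimates}\label{weyl}

In this section $\ep=1$. We derive estimates which depend only on $K$, and in particular not on time.

We use the Lagrangian description of conservative solutions, by which they are constructed for all times for data in $H^1(\R)$ and for step-like data; see \cite{BC} and \cite[Section 3]{GHR}. The equation is written as $u_t+uu_x+P_x=0$ with $P=\frac12e^{-|x|}*(u^2+\frac12u_x^2)$. The function $u$ is continuous, and $u$ and $P$ are bounded on compact time intervals. Their values $\hat u$, $\hat P$ along the particle paths $x=\hat x(\xi,t)$ satisfy
\begin{equation}\label{lagr}
\begin{gathered}
\hat x_t=\hat u,\qquad \hat u_t=-Q,\qquad h_t=2(\hat u^2-\hat P)\hat u_\xi,\\
\hat P_\xi=Q\hat x_\xi,\qquad Q_\xi=(\hat P-\hat u^2)\hat x_\xi-\tfrac12h,\qquad
h\hat x_\xi=\hat u_\xi^2 .
\end{gathered}
\end{equation}
All the functions and derivatives in (\ref{lagr}) are locally bounded, and $\hat x(\cdot,t)$ is nondecreasing and onto. For $t$ in a set $\mathcal T\ni0$ of full measure, $\hat x_\xi>0$ almost everywhere. By a \emph{conservative solution} we mean a function with such a description.

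For $\lb\in\C^*$ consider the system $\Psi_\xi=\mathcal U\Psi$, $\Psi_t=\mathcal W\Psi$, where
\[
\mathcal U=\frac1{16\lb}\begin{pmatrix}4\hat u_\xi&16\hat x_\xi\\
4\lb(\lb-\hat u)\hat x_\xi-h&-4\hat u_\xi\end{pmatrix},\quad
\mathcal W=\frac14\begin{pmatrix}0&-8\\ 2\lb(\hat u-\lb)+\hat P-\hat u^2&0\end{pmatrix}.
\]
Equations (\ref{lagr}) give $\mathcal U_t-\mathcal W_\xi+[\mathcal U,\mathcal W]=0$. So there is a fundamental matrix of determinant one, locally Lipschitz in $(\xi,t)$ and holomorphic in $\lb\in\C^*$.

A locally Lipschitz function of $(\xi,t)$ becomes a continuous function of $(x,t)\in\R\times\mathcal T$. A change of variables shows that the latter is in $W^{1,1}_{\rm loc}$ and obeys the usual chain rule. With $\Psi=(\psi,\chi)^{T}$ and $\mathcal D=\partial_t+u\partial_x$ we obtain
\begin{equation}\label{lax}
\begin{aligned}
\lb\psi_x&=\chi+\tfrac14u_x\psi,&\qquad 4\chi_x&=(\lb-u)\psi-u_x\psi_x,\\
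\mathcal D\psi&=-2\chi,& 4\mathcal D\chi&=\big(2\lb(u-\lb)+P-u^2\big)\psi .
\end{aligned}
\end{equation}
The first line holds for every $t\in\mathcal T$ and is the CH spectral problem $4\psi_{xx}=(1-m/\lb)\psi$. The ratio $M=\chi/\psi$ satisfies
\begin{equation}\label{ric}
M_x=\tfrac14(\lb-u)-\lb w^2,\qquad w=\psi_x/\psi=(M+\tfrac14u_x)/\lb .
\end{equation}
For $\eta\neq0$ the function $N=\im(\bar\psi\chi)/\eta$ satisfies
\begin{equation}\label{N}
N_x=|\psi_x|^2+\tfrac14|\psi|^2,\qquad
-N_t=u|\psi_x|^2+(4s-u)\tfrac14|\psi|^2 .
\end{equation}
For points $A,B\in\Pi$ we write $A\succeq B$ if $x_A-x_B\ge V|t_A-t_B|$.

\begin{proposition}\label{apriori}
Let $|m(\cdot,0)|\le K$. There are solutions $\Psi_\pm$ of (\ref{lax}), holomorphic in $\lb\in\Omega$, with $\psi_\pm(0,0)=1$, such that on $\R\times\mathcal T$ we have $\psi_\pm\ne0$ and
\begin{equation}\label{herg}
\mp M_\pm=\frac\lb2-\frac u4-\int\frac{d\tau_\pm(\zeta)}{\lb-\zeta},\qquad
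G:=\frac1{M_--M_+}=\int\frac{d\sigma(\zeta)}{\lb-\zeta}.
\end{equation}
Here $\tau_\pm$ are positive measures on $[-K,K]$ of mass at most $K^2$, $\sigma$ is a probability measure on $[-K,K]$, and $u=2\int\zeta\,d\sigma$. The quantities $P$ and $\int_x^{x+1}u_x^2$ are bounded by a constant depending only on $K$. Finally, $N_-(A)\ge N_-(B)>0$ if $A\succeq B$ and $\lb\in D\setminus\R$.
\end{proposition}

We begin the proof at $t=0$. For $\lb\in\Omega$ the values of $1-m/\lb$ lie on a segment which contains $1$ and misses $0$. Hence a constant multiple of the form $\int4|f_x|^2+(1-m/\lb)|f|^2$ is coercive on $H^1$. The Lax--Milgram lemma gives unique solutions $\psi_\pm\in H^1(\R_\pm)$ with $\psi_\pm(0)=1$. They are linearly independent, holomorphic in $\lb$ and real for real $\lb$. We continue them in time by (\ref{lax}).

Let $\eta>0$. By (\ref{N}),
\begin{equation}\label{speed}
|N_t|\le(|u|+4|\lb|)N_x .
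\end{equation}
Since $u$ is bounded on compact time intervals, the property that $N_\pm\to0$ as $x\to\pm\infty$ propagates from $t=0$ to all $t\in\mathcal T$. Therefore
\[
N_-=\int_{-\infty}^x\big(|\psi_{-,x}|^2+\tfrac14|\psi_-|^2\big)\ge\tfrac12|\psi_-|^2,\qquad N_->0,
\]
and likewise for $-N_+$. Thus $\psi_\pm\ne0$ and $\mp\im M_\pm\ge\eta/2$, so that $\im G<0$ and $|G|\le1/\eta$.

The Wronskian of $\Psi_\pm$ is constant, so
\begin{equation}\label{prod}
G(x,t)=G(0,0)\,\psi_+(x,t)\psi_-(x,t).
\end{equation}
Hence $G$ is holomorphic in $\Omega$ and real on $\Omega\cap\R$. It is then the Stieltjes transform of a nonzero positive measure $\sigma$ on $[-K,K]$, and it has no zeros in $\Omega$. It follows that $\psi_\pm$ have no zeros either, and that the Herglotz functions $\mp M_\pm$ are holomorphic in $\Omega$. We may write
\[
\mp M_\pm=a_\pm\lb+b_\pm-\int\frac{d\tau_\pm(\zeta)}{\lb-\zeta},\qquad a_\pm\ge\tfrac12 .
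\]

We now expand (\ref{ric}) at $\lb=\infty$. The leading order is $\mp\partial_xa_\pm=\frac14-a_\pm^2$. Its only solution on the whole line with $a_\pm\ge\frac12$ is $a_\pm=\frac12$, so $\sigma$ is a probability measure. Comparing the expansions of $G$ and $M_--M_+$, we see that $\sigma$ has mean $-(b_++b_-)$ and variance $\tau_+(\R)+\tau_-(\R)$. The variance is at most $K^2$.

The next order of (\ref{ric}) gives $b_\pm=-u/4+c_\pm e^{\pm x}$. Since $u$ and the mean of $\sigma$ are bounded, $c_\pm=0$. This proves (\ref{herg}) and the formula for $u$, and so $|u|\le2K$. The third order gives
\[
(1+\partial_x)\,\tau_-(\R)=\tfrac1{16}(u-u_x)^2,
\]
which bounds $\int_x^{x+1}u_x^2$ and hence $P$. Finally (\ref{speed}) now gives $|N_t|\le10KN_x$ for $\lb\in D\setminus\R$, which is the last assertion.\done

\section{The zero dispersion limit}

In this section we prove Theorem~\ref{main}(a). For a potential $\Theta$ we write $L_A(\lb)=\re\Theta(A,\lb)$, and we identify $y\in\R$ with the point $(y,0)$. The functions $L_y$ are given by (\ref{pot}) and are continuous in $\C^*$. We call $\Theta$ \emph{admissible} if
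\begin{itemize}
\item[(A1)] $L_A-L_B$ is nonnegative and subharmonic in $D$ whenever $A\succeq B$;
\item[(A2)] $|L_A-L_B|$ is subharmonic in $D$ for all $A,B\in\Pi$.
\end{itemize}

\subsection{Uniqueness of the admissible potential}

We use three elementary facts.

(F1) A continuous nonnegative function which is subharmonic where it is positive is subharmonic. In particular, for continuous $d$, the function $|d|$ is subharmonic if and only if both $d^\pm=\max(\pm d,0)$ are.

(F2) Suppose that locally uniformly bounded subharmonic functions $v_n$ converge off the real axis to a continuous function $v$. Then $v$ has a subharmonic extension, and $\limsup v_n\le v$ everywhere. This follows from dominated convergence and the mean value inequality.

(F3) Let $\mathcal C$ be the set of nonnegative subharmonic functions in $\C^*$ which are even in $\eta$, harmonic in $\Omega\cup\{\infty\}$ and equal to $1$ at $\infty$. Then $\mathcal C$ is locally uniformly bounded in $\C^*$, and its elements satisfy $v\ge c_0|\eta|$ in $D$ for some $c_0=c_0(K)>0$. Indeed $\frac13\le v(2iK)\le3$ by Harnack's inequality. The Herglotz representation in the upper half-plane then gives the lower bound and a bound in $L^1_{\rm loc}$, and the mean value inequality gives the upper bound.

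\begin{lemma}\label{cont}
If a potential satisfies (A1), then $L$ extends continuously to $\Pi\times\C^*$. Moreover, for $x'\ne x$,
\begin{equation}\label{sand}
L_{x-Vt}\le L_{(x,t)}\le L_{x+Vt}\ \text{ in }D,\qquad
\frac{L_{(x',t)}-L_{(x,t)}}{x'-x}\in\mathcal C .
\end{equation}
\end{lemma}

Indeed, (\ref{sand}) follows from (A1), (\ref{pot}) and the minimum principle in $|\lb|>K$. The functions $L_{(x,t)}-L_{x-Vt}$ and $L_{x+Vt}-L_{(x,t)}$ are subharmonic, hence upper semicontinuous. Their sum is continuous, so both are continuous. By (F3), $L$ is Lipschitz in $x$ locally uniformly in $\lb\in D$, and by (A1) it is then Lipschitz in $t$ as well.\done

The next lemma is a form of Carleman's inequality, or of the planar case of the monotonicity formula in \cite{ACF}.

\begin{lemma}\label{carl}
Let $d$ be continuous and $|d|$ subharmonic near the disc $|\zeta|\le r_0$, and let $d$ take both signs in every neighbourhood of $0$. Put $S_\pm(r)=\max_{|\zeta|\le r}d^\pm$. Let $\theta_\pm(\rho)$ be the angular length of the longest arc of $|\zeta|=\rho$ on which $\pm d>0$, and put $e=\pi/\theta_++\pi/\theta_--2$. Then $e\ge0$ and, for $r<r_0/4$ and an absolute constant $C$,
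\begin{equation}\label{carleq}
\frac{S_+(r)S_-(r)}{r^2}\le C\,\frac{S_+(r_0)S_-(r_0)}{r_0^2}
\exp\Big(-\int_{2r}^{r_0/2}e(\rho)\frac{d\rho}\rho\Big).
\end{equation}
\end{lemma}

We recall the proof. By the maximum principle $d$ takes both signs on every circle, and $\theta_++\theta_-\le2\pi$ gives $e\ge0$. Let $\mathcal E_\pm(\rho)$ be the Dirichlet integral of $d^\pm$ over $|\zeta|<\rho$. Subharmonicity and Wirtinger's inequality on each arc give, for almost every $\rho$,
\[
\mathcal E_\pm(\rho)\le\int_{|\zeta|=\rho}d^\pm\,\partial_\rho d^\pm
\le\frac{\rho\,\theta_\pm(\rho)}{2\pi}\,\mathcal E_\pm'(\rho).
\]
We integrate this from $2r$ to $r_0/2$. Caccioppoli's inequality gives $\mathcal E_\pm(r_0/2)\le CS_\pm(r_0)^2$. The mean value inequality and Wirtinger's inequality give $S_\pm(r)^2\le C\mathcal E_\pm(2r)$.\done

\begin{proposition}\label{uniq}
There is at most one admissible potential with datum $u_0$.
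\end{proposition}

To prove the proposition, take two admissible potentials, fix $A=(x,t)$ and put $d=L_A-\tilde L_A$. Suppose that $d(\lb_0)>0$ with $\lb_0\in D$. By (\ref{sand}) and the intermediate value theorem, there is $y$ such that $L_A>L_y>\tilde L_A$ at $\lb_0$. Near $\lb_0$ we then have
\[
d=|L_A-L_y|+|L_y-\tilde L_A|,
\]
which is subharmonic by (A2). The same applies to $-d$, so $|d|$ is subharmonic in $\C^*$.

In the variable $\zeta=1/\lb$, the function $d$ is harmonic near $0$ and vanishes at $0$, by (\ref{pot}). Unless $d\equiv0$, it takes both signs in every neighbourhood of $0$. But (\ref{sand}) gives $S_\pm(r_0)=O(r_0^{1/2})$, which contradicts (\ref{carleq}) as $r_0\to\infty$. Hence $L=\tilde L$, and so $\Theta=\tilde\Theta$.\done

\subsection{Convergence}

We apply Proposition~\ref{apriori} to the solution $u^\ep(\ep x,\ep t)$. A superscript $\ep$ on an object of Section~\ref{weyl} means that it is evaluated at $(x/\ep,t/\ep)$. We work along a sequence $\ep\to0$, so that almost every time, including $t=0$, belongs to all the rescaled sets $\mathcal T$.

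Put $\Theta^\ep=\ep\log(\psi^\ep_-/\psi^\ep_+)$, with $\Theta^\ep(0,0)=0$. By (\ref{lax}) and (\ref{herg}),
\begin{equation}\label{dtheta}
\Theta^\ep_x=\frac1{\lb G^\ep}=1-\frac{u^\ep}{2\lb}+O(\lb^{-2}),\qquad
\Theta^\ep_t=-(u^\ep+2\lb)\,\Theta^\ep_x .
\end{equation}
So $\Theta^\ep$ extends to $\Pi$ and satisfies the first condition in (\ref{pot}). It is Lipschitz in $(x,t)$, uniformly in $\ep$ and locally uniformly in $\lb\in\Omega$.

\begin{proposition}\label{conv}
Under the assumption (\ref{data}), $\Theta^\ep$ converges locally uniformly in $\Pi\times\Omega$ to an admissible potential with datum $u_0$.
\end{proposition}

By compactness and Proposition~\ref{uniq}, it suffices to show that the limit $\Theta$ of any convergent sequence is an admissible potential.

We first compute the initial value. Let $t=0$ and let $\lb$ be real and large. Since $\ep|u^\ep_x|\le K$, formulas (\ref{ric}) and (\ref{herg}) show that $w=w^\ep_-$ lies in $[\frac14,1]$. It solves $\ep w_x+w^2=\frac14(1-m^\ep/\lb)$. For every smooth $a(x)\ge0$ we get
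\[
\ep\,\partial_x|w-a|+\tfrac14|w-a|\le\big|\tfrac14(1-m^\ep/\lb)-a^2\big|+\ep|a_x| .
\]
We integrate over a bounded interval, let $\ep\to0$, and then let $a$ approach $\frac12\sqrt{1-u_0/\lb}$. This shows that $w^\ep_-\to\frac12\sqrt{1-u_0/\lb}$ in $L^1_{\rm loc}$. The same holds for $-w^\ep_+$. As $\Theta^\ep_x=w^\ep_--w^\ep_+$, the second condition in (\ref{pot}) follows for large real $\lb$, and then in $\Omega$ by analyticity.

Next let $A,B$ have times in all the rescaled sets $\mathcal T$, and let $\mathsf T^\ep(\lb)$ be the transfer matrix of (\ref{lax}) from $B/\ep$ to $A/\ep$. It is holomorphic in $\C^*$ with determinant one, so $2\ep\log\|\mathsf T^\ep\|$ is nonnegative and subharmonic there. It is also locally bounded, uniformly in $\ep$. To see this, we go from $B/\ep$ along a particle path to the time of $A/\ep$ and then move horizontally. By Proposition~\ref{apriori}, the integral of the norm of the coefficient matrix along this path is $O(1+|A-B|/\ep)$.

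For $\lb\in\Omega$ we use the fundamental matrix
\[
(\Psi_-,\Psi_+)=\begin{pmatrix}1&1\\M_-&M_+\end{pmatrix}
\begin{pmatrix}\psi_-&0\\0&\psi_+\end{pmatrix}.
\]
By (\ref{herg}) the first factor and its inverse are bounded. By (\ref{prod}), $\log|\psi_+\psi_-|$ is bounded, so $2\ep\log|\psi^\ep_\pm|\to\mp L$. Therefore
\[
2\ep\log\|\mathsf T^\ep(\lb)\|\to|L_A(\lb)-L_B(\lb)|,\qquad\lb\in\Omega,
\]
and (F2) gives (A2). A second use of (F2) extends (A2) to all $A,B$.

Finally, $N_\pm=|\psi_\pm|^2\im M_\pm/\eta$, so for $\eta\neq0$
\begin{equation}\label{logN}
\ep\log|N^\ep_\pm|\to\mp L .
\end{equation}
The last assertion of Proposition~\ref{apriori} gives $L_A\ge L_B$ in $D$ for $A\succeq B$. Together with (A2) this is (A1).\done

By (\ref{dtheta}), the coefficient of $1/\lb$ in $\Theta^\ep$ is a primitive in $x$ of $-u^\ep/2$; by continuity this holds at every time. These primitives converge locally uniformly, and $|u^\ep|\le2K$. This proves Theorem~\ref{main}(a), with the limit $\bar u$ given by $\Theta_x=1-\bar u/(2\lb)+O(\lb^{-2})$.

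\section{Modulation equations for the limit}

In this section we prove Theorem~\ref{main}(b) and Theorem~\ref{analytic}. We first show that each real spectral value is transported along a family of characteristics.

\subsection{Spectral characteristics}

\begin{lemma}\label{sign}
Let $d$ be continuous in a disc centred at $s\in\R$, even in $\eta$ and harmonic off the real axis, and let $|d|$ be subharmonic. There is an absolute constant $\kappa>0$ such that each of the following conditions implies $d\ge0$ in a neighbourhood of $s$.
\begin{itemize}
\item[(i)] For some $r$ such that $|\lb-s|\le4r$ lies in the disc, $d(s+ir)>0$ and $d\ge-\kappa\,d(s+ir)$ in $|\lb-s|\le4r$.
\item[(ii)] $\limsup_{r\to0^+}d(s+ir)/r>0$.
\end{itemize}
\end{lemma}

To prove (i) we normalize $s=0$, $r=1$, $d(i)=1$, and write $\lb=\xi+i\eta$. Harnack's inequality and Hopf's lemma give $d+\kappa\ge2c_1|\eta|$ in $|\lb|\le3$, with an absolute constant $c_1>0$. We take $\kappa=c_1$. For $|\xi_0|\le1$ consider
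\[
v=d+c_1\big((\xi-\xi_0)^2-\eta^2\big)\quad\text{in the square }|\xi-\xi_0|\le1,\ |\eta|\le1 .
\]
On the boundary $v\ge c_1(|\eta|+(\xi-\xi_0)^2-1)\ge0$. Off the real axis $v$ is harmonic. Near a real point where $v<0$ we have $d<0$, so $v$ is superharmonic there. Hence $v\ge0$ in the square. Taking $\xi=\xi_0$ gives $d\ge0$ for $|\xi|,|\eta|\le1$.

To prove (ii), suppose that $d(s+ir_n)\ge c\,r_n$ with $c>0$ and $r_n\to0$, but that $d$ takes negative values arbitrarily near $s$. We apply Lemma~\ref{carl} with centre $s$. By (i), both $S_\pm(4r_n)/r_n$ are bounded below. Then (\ref{carleq}) shows that both are bounded above and that $\int_0e(\rho)\,d\rho/\rho<\infty$.

By the gradient estimate for harmonic functions, $d>0$ in the two discs of radius $c_2r_n$ about $s\pm ir_n$, with $c_2>0$ independent of $n$. So $\theta_-(\rho)\le\pi-c_3$ for $|\rho-r_n|<c_2r_n/2$, with $c_3>0$. Since $\theta_++\theta_-\le2\pi$, the function $e$ is bounded below by a positive constant on all these intervals. This contradicts the convergence of the integral.\done

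Let $\Theta$ be the admissible potential. For $s\in I$ we write $A>_sB$ if $L_A-L_B$ is nonnegative and not identically zero in a complex neighbourhood of $s$. In that case $L_A-L_B$ is subharmonic near $s$, by (A2), and it is positive at nearby nonreal points.

\begin{proposition}\label{char}
There is a continuous function $Y:\Pi\times I\to\R$ such that
\[
A>_sy\iff y<Y(A,s),\qquad y>_sA\iff y>Y(A,s).
\]
It is strictly increasing in $x$, and it satisfies $|Y-x|\le Vt$ and $L_A(s)=L_{Y(A,s)}(s)$.
\end{proposition}

The relation $>_s$ is transitive and irreflexive. By Lemmas~\ref{cont} and \ref{sign}(i) it is open in $(A,B,s)$. By (A1) and (\ref{pot}) it holds whenever $A\succeq B$ and $A\ne B$. If $x'>x$, then $L_{(x',t)}-L_{(x,t)}\ge c_0(x'-x)|\eta|$ by (F3). So Lemma~\ref{sign}(ii) shows that every point $B$ satisfies
\begin{equation}\label{alt}
(x',t)>_sB\quad\text{or}\quad B>_s(x,t).
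\end{equation}

Put $Y(A,s)=\sup\{y:A>_sy\}$, which lies in $[x-Vt,x+Vt]$. For $y<Y$ we have $A>_sy$ by transitivity. For $y>Y$ we apply (\ref{alt}) to $y$ and a point of $(Y,y)$, with $B=A$, and get $y>_sA$. By openness neither relation holds for $y=Y$, and $Y$ is continuous. Strict monotonicity follows from (\ref{alt}) with $B=Y(x,t,s)$. Letting $y\to Y$ from both sides gives $L_A(s)=L_Y(s)$.\done

\subsection{Existence and uniqueness of the weak solution}

\begin{proposition}\label{exist}
If $u_0$ is continuous almost everywhere, the admissible potential is a weak solution.
\end{proposition}

At a point $A$ of differentiability, (S1) follows from (\ref{pot}). Property (S2) follows from (A1), (F2) and (F3), applied to the difference quotients in the directions $(V,\pm1)$. It remains to prove (S3).

Let $Z_+$ and $Z_-$ be the interiors of the subsets of $\R\times I$ where $u_0(y)/s>1$ and $u_0(y)/s<1$, respectively. We call $s$ a \emph{band point} of $A$ if $(Y(A,s),s)\in Z_+$, and a \emph{gap point} if $(Y(A,s),s)\in Z_-$. Both conditions are open in $(A,s)$.

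The function $\re\sqrt{1-u/\lb}$ vanishes on the open segment between $0$ and $u$ and is harmonic off its closure. Near a band point, $L_A(s)=L_{Y(A,s)}(s)$ is therefore independent of $A$. The difference quotients in $x$ then vanish on a fixed real interval, and by reflection so does $\gamma$.

At a gap point take $y_1<Y<y_2$ close to $Y$. By Proposition~\ref{char}, for all nearby $A$ the functions $L_A-L_{y_1}$ and $L_{y_2}-L_A$ are subharmonic in a fixed disc about $s$. Their sum is harmonic, so both are harmonic, and so is $\gamma$.

We must show that the band points carry $\Delta\gamma$. Define positive measures $\mathfrak m_t$ on $\R\times I$ by
\[
\mathfrak m_t([x_1,x_2]\times S)=\Delta\big(L_{(x_2,t)}-L_{(x_1,t)}\big)(S).
\]
For almost every $t$ we have $\mathfrak m_t=dx\,\Delta\gamma$. The measure $\mathfrak m_0$ is absolutely continuous and is carried by $\{u_0(y)/s>1\}$. Since $u_0$ is continuous almost everywhere, $\mathfrak m_0$ is carried by $Z_+$.

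Let $\mathcal Y(x,s)=(Y(x,t,s),s)$ and let $\mathcal R=(y_1,y_2)\times S$ be an open rectangle. If $\mathcal Y$ maps $[x_1,x_2]\times S'$ into $\mathcal R$, then $L_{(x_1,t)}-L_{y_1}$ and $L_{y_2}-L_{(x_2,t)}$ are subharmonic near $S'$. Hence
\[
\mathfrak m_t([x_1,x_2]\times S')\le\mathfrak m_0((y_1,y_2)\times S').
\]
Since $Y$ is continuous and increasing in $x$, every compact subset of $\mathcal Y^{-1}(\mathcal R)$ is covered by finitely many such rectangles with disjoint sets $S'$. So $\mathfrak m_t(\mathcal Y^{-1}(\mathcal R))\le\mathfrak m_0(\mathcal R)$. The complement of $Z_+$ can be covered by open rectangles of arbitrarily small total $\mathfrak m_0$-measure. Thus $\mathfrak m_t$ is carried by $\mathcal Y^{-1}(Z_+)$, and (S3) holds almost everywhere.\done

\begin{proposition}\label{weakadm}
Every weak solution is admissible.
\end{proposition}

To prove the proposition, let $L^n$ be mollifications of $L$ in $(x,t)$. For every state $\gamma\in\mathcal C$. If $A\succeq B$ are interior points, $L^n_A-L^n_B$ is an average of functions $a\gamma-b\delta$ with $a\ge V|b|$. So (A1) follows from (S2), (F2) and (F3), and Lemma~\ref{cont} applies.

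Let $\phi\ge0$ be smooth with compact support in $D$, and let $\vartheta\in C^1(\R)$. We claim that the bounded form
\[
\alpha_\vartheta=\Big(\int\phi\,\vartheta(L)\,\Delta\gamma\Big)dx
-\Big(\int\phi\,\vartheta(L)\,\Delta\delta\Big)dt
\]
is closed. We test the equation $\partial_t\Delta\gamma+\partial_x\Delta\delta=0$ against $f(x,t)\phi\,\vartheta(L^n)$, where $f$ is a test function in the interior of $\Pi$. Since $|L^n_t|\le VL^n_x$ and $|\Delta\delta|\le V\Delta\gamma$, the terms containing $\vartheta'$ are bounded by a constant times
\[
\iint|f|\Big(\int\phi\,L^n_x\,\Delta\gamma\Big)dx\,dt .
\]
For almost every $(x,t)$ the functions $L^n_x\in\mathcal C$ converge to $\gamma$ in $\Omega$. By (F2), $\limsup L^n_x\le\gamma$ everywhere in $D$, and by (S3) the right side vanishes $\Delta\gamma$-almost everywhere. The integral tends to zero by dominated convergence, which proves the claim. Thus $\alpha_\vartheta=d\Lambda_\vartheta$ for a Lipschitz function $\Lambda_\vartheta$ on $\Pi$, which is nondecreasing in $x$ if $\vartheta\ge0$.

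Now suppose that $L_A(s)>L_B(s)$ at some $s\in I$. Choose $B'\preceq B$ at the time of $A$ and to the left of $A$. Choose $A'\succeq A$ at the time of $B$ and to the right of $B$. By (A1), $L(s)\le L_B(s)$ on the segment $BB'$ and $L(s)\ge L_A(s)$ on the segment $AA'$. So there is $0\le\vartheta\le1$ such that, for $\lb$ in a small disc about $s$, we have $\vartheta(L)=0$ near $BB'$ and $\vartheta(L)=1$ near $AA'$. If $\phi$ is supported in this disc, then
\[
\Lambda_\vartheta(B)=\Lambda_\vartheta(B')\le\Lambda_\vartheta(A),\qquad
\Lambda_{1-\vartheta}(B)\le\Lambda_{1-\vartheta}(A')=\Lambda_{1-\vartheta}(A).
\]
Since $\Lambda_\vartheta+\Lambda_{1-\vartheta}=\int L\,\Delta\phi$ up to a constant, we get $\int(L_A-L_B)\Delta\phi\ge0$. Thus $L_A-L_B$ is subharmonic wherever it is positive, and (F1) gives (A2).\done

Theorem~\ref{main}(b) follows from Propositions~\ref{uniq}, \ref{conv}, \ref{exist} and \ref{weakadm}.

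\begin{remark}\label{sharp}\rm
Let $\mathcal K\subset[0,1]$ be a Cantor set of positive measure, and let $u_0=2$ on $\mathcal K$ and $u_0=1$ elsewhere. Then the zero dispersion limit exists, but there is no weak solution.

Indeed, a weak solution would be admissible. Suppose that at a point $A$ of differentiability with $t>0$ the function $\gamma$ vanishes on an interval $S\subset(1,2)$. Then $S$ contains no gap points, so $Y(A,S)\subset\mathcal K$, and $Y(A,\cdot)$ equals a constant $y$ on $S$. By Lemma~\ref{sign}(ii), $L_A-L_y$ vanishes on $S$ together with its normal derivative. It is then identically zero, contrary to (\ref{pot}). So (S3) forces $\mathfrak m_t(\R\times(1,2))=0$ for almost every $t$. But (A1) gives $\mathfrak m_t(\R\times(1,2))\ge\mathfrak m_0([0,1]\times(1,2))>0$.
\end{remark}

\subsection{Analytic initial data}

In this subsection we prove Theorem~\ref{analytic}. We may assume that $u_0$ is not constant. We call $s$ an \emph{edge} of $A$ if $u_0(Y(A,s))=s$. Every other $s\in I$ is a band point or a gap point. Small positive $s$ are band points, locally uniformly in $A$, while $s<0$ and $s>K$ are gap points. An edge is \emph{critical} if $u_0'(Y(A,s))=0$.

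Let $s_0$ be a noncritical edge of $A_0$, and put $y_0=Y(A_0,s_0)$. We treat the case $u_0'(y_0)<0$; in the other case one exchanges $y_1$ and $y_2$ below and changes the sign of $L$. Let $y(s)$ be the local inverse of $u_0$, and fix $y_1<y_0<y_2$ close to $y_0$. For $(A,\lb)$ near $(A_0,s_0)$ the functions $L_A-L_{y_1}$ and $L_{y_2}-L_A$ are subharmonic, and they are nonnegative on the real axis. The Laplacian of their sum is $2n(s)\,ds$, where
\begin{equation}\label{dens}
n(s)=\int_{y_1}^{y(s)}\frac{u_0(y)\,dy}{2s^{3/2}\sqrt{u_0(y)-s}} .
\end{equation}
The substitution $u_0(y)=s+(u_0(y_1)-s)\xi^2$ shows that $n$ is analytic near $s_0$. Let $f$ be the harmonic function near $s_0$ with $f=0$ and $f_\eta=n$ on the real axis. In the upper half-disc put
\[
v=L_A-L_{y_1}-f,\qquad \varphi=v_s-iv_\eta,\qquad \Phi=\varphi^2 .
\]
On the real axis $v\ge0$ and $-n\le v_\eta\le0$. At band points and edges $v=0$, by Proposition~\ref{char}. Near gap points $L_{y_2}-L_A$ is harmonic, so $v_\eta=0$. Hence $v_sv_\eta=0$ almost everywhere on the axis.

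Up to a holomorphic function, $\varphi$ is the Cauchy integral of a bounded density. So it is locally in the Hardy class $H^2$, uniformly in $A$. Then $\Phi$ is locally in the Hardy class $H^1$ and has real boundary values. By reflection it is holomorphic in a fixed disc about $s_0$. It is bounded there uniformly in $A$, and therefore continuous in $A$.

The sign of $\Phi$ distinguishes bands from gaps. If $\Phi(s)>0$, then $v_s(s)\ne0$, so $v(s)>0$ and $s$ is a gap point. If $\Phi(s)<0$, then $v_\eta(s)<0$ and $v(s)=0$. In this case (\ref{dens}) shows that, for $y<y(s)$ close to $y(s)$, the function $L_y-L_A$ vanishes at $s$ with positive normal derivative. Lemma~\ref{sign}(ii) gives $Y(A,s)<y<y(s)$, so $s$ is a band point. In particular every edge is a zero of $\Phi$, and every simple real zero is an edge separating a band from a gap.

Let $\mathcal O$ be the set of points $A$ all of whose edges are noncritical and are simple zeros of the corresponding $\Phi$. The edges of a point form a compact set, and a limit of edges is an edge. So $\mathcal O$ is open, and its points have finitely many edges $\beta_1<\dots<\beta_{2g+1}$, with $g$ locally constant and $\vb$ continuous. Almost everywhere in $\mathcal O$, the pair $(\Theta_x,-\Theta_t)$ is the state of Proposition~\ref{states} with these edges. Hence $\Theta$ is $C^1$ in $\mathcal O$, and
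\[
\Phi_x=2\varphi\,\partial_\lb p,\qquad \Phi_t=-2\varphi\,\partial_\lb q .
\]
The square roots at $\beta_i$ cancel in these products, which are thus holomorphic near $\beta_i$ and continuous in $A$. The implicit function theorem applied to $\Phi(A,\beta_i)=0$ shows that $\beta_i$ is $C^1$ and satisfies (\ref{diag}).

It remains to fix $t$ and show that $(x,t)\in\mathcal O$ for almost every $x$. Since $u_0$ has countably many critical points and $Y$ is strictly increasing in $x$, critical edges occur for countably many $x$. The pairs $(A,s)$ with $s$ a noncritical edge are covered by countably many small neighbourhoods as above, and we work in one of them.

Suppose that an edge is a double zero of $\Phi$. Then the nearby real points are all band points or all gap points. So the edge is a strict local extremum of the function $x(s)$ defined by $Y(x(s),t,s)=y(s)$. This happens for countably many $x$.

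Suppose finally that edges $s$ of $(x,t)$ and $s'$ of $(x',t)$ are zeros of order at least three, where we allow $\Phi\equiv0$. The corresponding functions satisfy $|v|\le C|\lb-s|^{5/2}$ and $|v'|\le C|\lb-s'|^{5/2}$ with a uniform $C$. Evaluating $v'-v=L_{(x',t)}-L_{(x,t)}$ at $s+i\eta$ and using (F3), we find
\[
c_0|x-x'|\,\eta\le2C(\eta+|s-s'|)^{5/2}.
\]
Letting $\eta\downarrow|s-s'|$ gives $|x-x'|\le C'|s-s'|^{3/2}$. If we divide the range of $s$ into $j$ equal parts, the set of such $x$ is covered by intervals of total length $O(j^{-1/2})$. It is therefore a null set.\done

\section{Structure of the oscillations}

In this section we prove Theorem~\ref{main}(c). The first step adapts Kotani's argument \cite{Ko}, with a Young measure in place of an ergodic measure.

Along a subsequence, the maps $A\mapsto\sigma^\ep(A)$ generate Young measures $\pi_A$ on the compact space of probability measures on $[-K,K]$. Let $\eta>0$ and put $\ell_\pm=\mp\im M_\pm>0$. Equations (\ref{N}) and (\ref{ric}) give, in the variables of Section~\ref{weyl},
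\begin{gather*}
\mp\partial_x\log|N_\pm|=\eta\,\frac{|w_\pm|^2+\frac14}{\ell_\pm},\\
\partial_\lb\frac1{\lb G}=2G\big(w_+w_-+\tfrac14\big)
-\partial_x\big(G\,\partial_\lb(M_++M_-)\big).
\end{gather*}
The second identity follows from $\partial_x\partial_\lb M=\frac14+w^2-2w\,\partial_\lb M$ and $G_x=(w_++w_-)G$. By (\ref{logN}) and (\ref{dtheta}) we obtain, in the sense of distributions on $\Pi$,
\begin{equation}\label{means}
\frac{|w^\ep_\pm|^2+\frac14}{\ell^\ep_\pm}\to\frac\gamma\eta,\qquad
2G^\ep\big(w^\ep_+w^\ep_-+\tfrac14\big)\to\partial_\lb p .
\end{equation}

\begin{lemma}\label{refl}
For almost every $A\in\Pi_g$, the measure $\pi_A$ is carried by the compact set $\Sigma(A)$ of those $\sigma$ whose Stieltjes transform is
\begin{equation}\label{GF}
G=\frac{F(\lb)}{\sqrt{R(\lb)}},\qquad F=\prod_{j=1}^g(\lb-\mu_j),\quad
\mu_j\in[\beta_{2j-1},\beta_{2j}].
\end{equation}
\end{lemma}

To prove the lemma we first locate the support of $\sigma$. Since $\mp\im(\lb w_\pm)>0$, the function
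\[
\lb^2w_+w_-G=\Big(\frac1{\lb w_+}-\frac1{\lb w_-}\Big)^{-1}
\]
has negative imaginary part. Put $\langle G\rangle=\int G\,d\pi_A$. By (\ref{means}), for almost every $A$,
\[
\im\big[\lb^2\big(\partial_\lb p-\tfrac12\langle G\rangle\big)\big]\le0\qquad(\eta>0).
\]
On $\R\setminus E$ the function $\partial_\lb p$ is real and analytic, and $\lb\ne0$. Stieltjes inversion shows that the measure $\int\sigma\,d\pi_A$ vanishes there. So $\pi_A$-almost every $\sigma$ is supported in $E$.

Next, $\ell_++\ell_-=\im(1/G)=|G|^2/|\im G|$. This gives
\[
2|Gw_+w_-|\le\frac12\sum_\pm\frac{|w_\pm|^2}{\ell_\pm},\qquad
\frac18\sum_\pm\frac1{\ell_\pm}+\frac12\im G\ge\frac{(\re G)^2}{2|\im G|}.
\]
Combining these inequalities with (\ref{means}) and $\im\partial_\lb p=-\gamma_\eta$, we find that for almost every $A$ and all $\eta>0$
\[
\int\frac{(\re G)^2}{2|\im G|}\,d\pi_A\le\frac\gamma\eta-\gamma_\eta .
\]
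Across a band $\gamma$ continues as an odd harmonic function of $\eta$, so the right side tends to zero as $\eta\to0$. By Fatou's lemma and Fubini's theorem, $\pi_A$-almost every $G$ has $\re G(s+i0)=0$ almost everywhere on $E$.

For such a $G$, the argument of $G(s+i0)$ is $-\pi/2$ almost everywhere on $E$, is $-\pi$ to the left of $E$, and is $0$ to the right of $E$. On the $j$-th gap $G$ is real and decreasing, so its argument passes from $0$ to $-\pi$ at a single point $\mu_j$ of the closed gap. The exponential Herglotz representation and $G\sim1/\lb$ give (\ref{GF}), as in \cite{Cr}.\done

We can now finish the proof of the theorem. By the lemma, the distance from $\sigma^\ep(A)$ to $\Sigma(A)$ tends to zero locally in measure on $\Pi_g$. Translations are continuous in measure, so the same is true of the distance from $\sigma^\ep(A+\ep(X,T))$ to $\Sigma(A)$, for each fixed $(X,T)$. We pass to a subsequence along which, for almost every $A\in\Pi_g$, this distance tends to zero for all rational $(X,T)$. Fix such an $A$ with $t>0$. It suffices to show that the functions $u^\ep(A+\ep(X,T))$ are precompact and that every limit is a $g$-phase wave with parameters $\vb(A)$.

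We regard $u$, $G$ and $J=(M_++M_-)G$ as functions of $(X,T)$. Equations (\ref{lax}) and (\ref{ric}) give
\begin{equation}\label{GJ}
\begin{gathered}
\lb G_X=J+\tfrac12u_XG,\qquad G_T+(u+2\lb)G_X=u_XG,\\
2\lb(GJ)_X=3J^2+u_XGJ-\tfrac14u_X^2G^2+\lb(\lb-u)G^2-1 .
\end{gathered}
\end{equation}
By Proposition~\ref{apriori} and $|P_X|\le P$, the first derivatives of $u$ and $G$ are bounded in $L^\infty_TL^2_{X,\rm loc}$. So $u$ and $G$ are uniformly H\"older continuous. The function $J$ is bounded in $L^\infty$ and in $W^{1,1}_{\rm loc}$. Along a further subsequence, $u\to U$ and $G$ converge locally uniformly, $J$ converges in $L^2_{\rm loc}$, and $u_X^2\rightharpoonup U_X^2+\upsilon$ for some measure $\upsilon\ge0$.

The limit of $G$ has the form (\ref{GF}) at rational points, hence everywhere. The formula $u=2\int\zeta\,d\sigma$ gives $U=\sum\beta_i-2\sum\mu_j$. Equations (\ref{GJ}) hold in the limit with $U_X^2+\upsilon$ in place of $u_X^2$. We eliminate $J$ and multiply the last equation by $R$, which turns it into a polynomial identity in $\lb$. At $\lb=0$ it reads $\upsilon F(0)^2=0$. Since $F(0)\neq0$, we get $\upsilon=0$, and what remains is the weak form of (\ref{wave}).

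The coefficient of $\lb$ in the first equation of (\ref{wave}) gives $U-U_{XX}=\prod_i\beta_i/F(0)^2$. For $\lb<0$, where $F\ne0$, the same equation is a regular second order equation for $F$. By induction $F$ is smooth in $X$, and by the second equation it is smooth in $T$. The $\mu_j$ are simple roots of $F$, so they are smooth too. Thus $U$ is a $g$-phase wave, and Theorem~\ref{main} is proved.\done

\end{document}
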